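\documentclass[a4paper,10pt,reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\Ree}{Re}
\DeclareMathOperator{\Imm}{Im}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Optimal Regularity for the Hyperbolic Signorini Problem]{Optimal Regularity for the Signorini Problem for the Wave Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the optimal regularity of solutions to the wave equation in a half-space with a Signorini boundary condition, in every dimension. Sobolev regularity $H^s$ is propagated precisely for $1\le s<\frac32$, and smoother data lead to solutions in $B^{3/2}_{2,\infty}$. In two space dimensions these solutions are H\"older continuous with the optimal exponent $\frac12$, while in three dimensions smooth data can produce a discontinuity. The proof tests the equation for the Dirichlet-to-Neumann map with L\'evy generators whose jumps are directed forward in time.
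\end{abstract}

\maketitle

\section{The Signorini Problem for the Wave Equation}

\subsection{Set-up}
The hyperbolic Signorini problem describes a wave whose boundary values have to stay above a rigid obstacle. Let $n\ge2$, $Q=(0,\infty)\times\R^n_+$, $\Sigma=\R\times\R^{n-1}\times\{0\}$ and $\Sigma_+=\Sigma\cap\{t>0\}$. The problem reads
\begin{align}\label{eq:main}
\begin{split}
\p_t^2u-\Delta u&=f\quad\text{in }Q,\\
u\ge\varphi,\quad -\p_nu\ge0,\quad (u-\varphi)\,\p_nu&=0\quad\text{on }\Sigma_+,\\
(u,\p_tu)|_{t=0}&=(u_0,u_1)\quad\text{in }\R^n_+.
\end{split}
\end{align}
We call $p=-\p_nu|_{\Sigma_+}$ the \emph{contact force} and extend it by zero to $t<0$. For $s\ge1$ the data are said to be \emph{of class $s$} if $u_0\ge\varphi(0,\cdot)$ on $\p\R^n_+$ and
\[
\cN_s:=\|u_0\|_{H^s(\R^n_+)}+\|u_1\|_{H^{s-1}(\R^n_+)}+\|f\|_{H^{s-1}(Q)}+\|\varphi\|_{H^s(\Sigma)}<\infty .
\]
No further compatibility conditions are imposed.

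For the elliptic and the parabolic Signorini problem the optimal regularity of solutions is known, by the work of Athanasopoulos and Caffarelli \cite{AC04} and of Danielli, Garofalo, Petrosyan and To \cite{DGPT17}. The proofs depend on maximum principles and monotonicity formulas. These tools are not available for \eqref{eq:main}, which is the scalar model for dynamic contact without viscosity \cite{DL76,EJK05}. Its study has therefore concentrated on solvability. Lebeau and Schatzman \cite{LS84} rewrote the problem as a variational inequality on the boundary. For data which are more regular than the energy class, they obtained a unique finite energy solution and proved conservation of energy. Kim \cite{K89} constructed weak solutions in bounded domains. Further results on the boundary formulation and on its discretization are contained in \cite{C99,GMOS18}. In one space dimension, obstacle problems for the wave equation can be analysed along characteristics, and Lipschitz and Sobolev estimates are available, see \cite{S80,FF20}.

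To the best of our knowledge, for $n\ge2$ the optimal regularity in \eqref{eq:main} has remained open, and no estimate for $u$ in $Q$ above the energy class was known, even for smooth data.

\subsection{Main results}
When the boundary hits the obstacle with nonzero speed, the velocity jumps. A function with a jump has half a derivative in the sense of $B^{1/2}_{2,\infty}$. Our first result shows that, measured in $L^2$, nothing worse can happen, no matter how complicated the contact set is.

\begin{thm}\label{thm:opt}
Let the data be of class $s>\frac32$. Then \eqref{eq:main} has a unique weak solution, and
\begin{equation}\label{eq:opt}
\sup_{t\ge0}e^{-t}\Big(\|u(t)\|_{B^{3/2}_{2,\infty}(\R^n_+)}+\|\p_tu(t)\|_{B^{1/2}_{2,\infty}(\R^n_+)}\Big)+\|e^{-t}p\|_{B^{1/2}_{2,\infty}(\Sigma)}\le C_{n,s}\,\cN_s .
\end{equation}
If $n=2$, then $u\in C^{0,\frac12}([0,T]\times\overline{\R^2_+})$ for every $T<\infty$.
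\end{thm}

Below this threshold, the regularity of the data is propagated without loss.

\begin{thm}\label{thm:prop}
Let the data be of class $s$ with $1\le s<\frac32$. Then \eqref{eq:main} has a unique weak solution. It belongs to $C([0,\infty);H^s(\R^n_+))\cap C^1([0,\infty);H^{s-1}(\R^n_+))$, and
\[
\sup_{t\ge0}e^{-t}\Big(\|u(t)\|_{H^s(\R^n_+)}+\|\p_tu(t)\|_{H^{s-1}(\R^n_+)}\Big)+\|e^{-t}p\|_{H^{s-1}(\Sigma)}\le C_{n,s}\,\cN_s .
\]
\end{thm}

Both theorems are sharp. Moreover, the wave emitted by an impact can focus, so that continuity holds in two dimensions but not in three.

\begin{thm}\label{thm:sharp}
Let $n\in\{2,3\}$ and $u_0=u_1=0$, $f=0$. There is an obstacle $\varphi\in C_c^\infty(\Sigma_+)$ for which the solution of \eqref{eq:main} has the following properties.
\begin{itemize}
\item[(i)] For $2<t<3$ and $q<\infty$ we have $u(t)\notin B^{3/2}_{2,q}(\R^n_+)$ and $\p_tu(t)\notin B^{1/2}_{2,q}(\R^n_+)$. Moreover, $e^{-t}p\notin B^{1/2}_{2,q}(\Sigma)$. In particular $u(t)\notin H^{3/2}(\R^n_+)$.
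\item[(ii)] There is a point of $Q$ near which $u$ is not of class $C^{0,\beta}$ for any $\beta>\frac12$ if $n=2$, and at which $u$ is essentially discontinuous if $n=3$.
\end{itemize}
\end{thm}

The Besov exponents in \eqref{eq:opt} are also optimal for $n\ge4$, see Remark \ref{rmk:highdim}.

The proofs of Theorems \ref{thm:opt} and \ref{thm:prop} rest on the sign of a Taylor remainder. Where $p>0$, the gap $g=u-\varphi$ and its time derivative vanish. Hence, for $h>0$,
\begin{equation}\label{eq:taylor}
p\,\big(g(t)-g(t+h)+h\,\p_tg(t)\big)\le0 .
\end{equation}
The symbol of the expression in brackets is $(1-\cos h\tau)+i(h\tau-\sin h\tau)$. Its real part is nonnegative and its imaginary part has the sign of $\tau$. The symbol of the Dirichlet-to-Neumann map, which relates $p$ to $g$, has the same two properties. This makes \eqref{eq:taylor} coercive also on the frequencies of propagating waves, where the real part of the Dirichlet-to-Neumann symbol, and with it the usual monotonicity argument, gains no derivatives.

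The boundary formulation and the uniqueness argument are due to Lebeau and Schatzman \cite{LS84}. The sign of L\'evy generators at a minimum point is classical \cite{Co65}, as is its counterpart for convex functions, cf.\ \cite{CC03}. The new ingredient is the use of the one-sided multipliers \eqref{eq:taylor}. Our results concern the scalar equation and a flat boundary, and we make no claim about curved boundaries or the Lam\'e system.

\subsection{Outline}
Section \ref{sec:DtN} contains the linear theory of the Dirichlet-to-Neumann map and the coercivity of the multipliers. In Section \ref{sec:red} we transfer \eqref{eq:main} to the boundary and solve the resulting problem. The three theorems are proved in Section \ref{sec:proofs}.

\subsection{Notation}
\begin{itemize}
\item We write $x=(x',x_n)$ and $\R^n_+=\{x_n>0\}$. A hat denotes the unitary Fourier transform in $(t,x')$, with dual variables $(\tau,\xi)$. We set $\kappa=|(\tau,\xi)|$, $\langle r\rangle=(1+|r|^2)^{1/2}$ and $k=\langle\kappa\rangle$. The Fourier multiplier with symbol $m$ is $m(D)$.
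\item Functions of $(t,x)$ are real valued, and $r^-=\max(-r,0)$. By $(\cdot,\cdot)$ and $\|\cdot\|$ we denote the scalar product and the norm of $L^2(\Sigma)$, and $\one_+$ is the indicator function of $\{t>0\}$. We write $A\simeq B$ if $cA\le B\le CA$. Unless stated otherwise, constants depend only on $n$ and on the Sobolev exponents.
\item We use the real interpolation identity $B^{m+1/2}_{2,\infty}=(H^m,H^{m+1})_{1/2,\infty}$. Recall that $v\in B^{1/2}_{2,\infty}(\Sigma)$ if and only if $v\in L^2$ and $\|v(\cdot+y)-v\|\le C|y|^{1/2}$. For these facts and the standard embeddings see \cite{BL76,T78}.
\item Let $\cB(u,\zeta)=\int_Q(\nabla u\cdot\nabla\zeta-\p_tu\,\p_t\zeta)\,dx\,dt$ and $0<T\le\infty$. A function is \emph{admissible} if it belongs to $H^1((0,T')\times\R^n_+)$ for all $T'<T$ and its trace is at least $\varphi$ for $0<t<T$. A \emph{weak solution} of \eqref{eq:main} on $(0,T)$ is an admissible $u$ with $u(0)=u_0$ such that
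\begin{equation}\label{eq:weak}
\cB(u,v-u)\ge\int_Qf\,(v-u)\,dx\,dt+\int_{\R^n_+}u_1\,(v-u)(0)\,dx
\end{equation}
for all admissible $v$ which agree with $u$ after some time $T'<T$. If no interval is specified, then $T=\infty$.
\end{itemize}

\section{The Dirichlet-to-Neumann Operator}\label{sec:DtN}

Let $\gamma\ge1$. If $z$ solves the wave equation, then $e^{-\gamma t}z$ is annihilated by $L_\gamma=(\p_t+\gamma)^2-\Delta$. After the Fourier transform $L_\gamma$ becomes $\lambda_\gamma^2-\p_n^2$, where
\[
\lambda_\gamma(\tau,\xi)=\sqrt{(\gamma+i\tau)^2+|\xi|^2},\qquad \Ree\lambda_\gamma>0 .
\]
The decaying solution is $e^{-\lambda_\gamma x_n}$. Thus the Dirichlet-to-Neumann operator is $\Lambda_\gamma=\lambda_\gamma(D)$. We omit the index if $\gamma=1$.

\begin{lem}\label{lem:symbol}
\begin{itemize}
\item[(i)] We have $\Ree\lambda_\gamma\ge\gamma$, $\Ree\lambda_\gamma\Imm\lambda_\gamma=\gamma\tau$ and $|\lambda_\gamma|^2\le\gamma^2+\kappa^2$.
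\item[(ii)] With $\delta=\langle|\tau|-|\xi|\rangle$ we have $|\lambda|\simeq(k\delta)^{1/2}$. In particular $ck^{1/2}\le|\lambda|\le k$. Moreover,
\begin{equation}\label{eq:symbol}
k\le C|\lambda|\Ree\lambda,\qquad (1+|\xi|)\Ree\lambda+\tau\Imm\lambda\ge\tfrac12k|\lambda| .
\end{equation}
\item[(iii)] If $v\in L^2(\Sigma)$ vanishes for $t<0$, then so do $\Lambda^{-1}v$ and $e^{-x_n\Lambda}v$, $x_n>0$. For such $v$ and $\mu>0$ we have $e^{-\mu t}\Lambda^{-1}v=\Lambda_{1+\mu}^{-1}(e^{-\mu t}v)$.
\end{itemize}
\end{lem}

\begin{proof}
The imaginary part of $\lambda_\gamma^2$ gives the identity in (i). The real part then shows that $r=\Ree\lambda_\gamma$ solves $r^2-\gamma^2\tau^2r^{-2}=\gamma^2-\tau^2+|\xi|^2$. The left hand side is increasing in $r$ and equals $\gamma^2-\tau^2$ at $r=\gamma$, so $r\ge\gamma$. The upper bound follows from the triangle inequality.

The first claim in (ii) is a consequence of $\lambda^2=(1+i(\tau+|\xi|))(1+i(\tau-|\xi|))$. For \eqref{eq:symbol} we distinguish two cases, according to the sign of $\Ree(\lambda^2)$. If $|\tau|\le\langle\xi\rangle$, then
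\begin{equation}\label{eq:elliptic}
|\lambda|\le\sqrt2\,\Ree\lambda\quad\text{and}\quad k\le\sqrt2\,\langle\xi\rangle .
\end{equation}
Together with $|\lambda|^2\ge ck$ this gives both inequalities. If $|\tau|>\langle\xi\rangle$, then $|\lambda|\le\sqrt2\,|\Imm\lambda|$ and $k\le\sqrt2\,|\tau|$, and we conclude by $|\lambda|\Ree\lambda\ge|\tau|$ and $\tau\Imm\lambda\ge0$.

Finally, $\lambda_\gamma$ is a holomorphic function of $\gamma+i\tau$, and $1/\lambda_\gamma$ and $e^{-\lambda_\gamma x_n}$ are bounded for $\gamma\ge1$. Hence (iii) follows from the Paley--Wiener theorem.
\end{proof}

For $\sigma\ge0$ we define spaces $X^\sigma$ and $Y^\sigma=\Lambda X^\sigma$ of functions on $\Sigma$ by
\[
\|Z\|_{X^\sigma}^2=\int k^{1+2\sigma}|\lambda|\,|\hat Z|^2\,d\tau\,d\xi,\qquad
\|P\|_{Y^\sigma}^2=\int\frac{k^{1+2\sigma}}{|\lambda|}\,|\hat P|^2\,d\tau\,d\xi .
\]
They will contain the Dirichlet and the Neumann data of waves of regularity $H^{1+\sigma}$. Lemma \ref{lem:symbol}(ii) gives
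\begin{equation}\label{eq:embed}
H^{1+\sigma}(\Sigma)\subset X^\sigma\subset H^{\frac34+\sigma}(\Sigma),\qquad H^{\frac14+\sigma}(\Sigma)\subset Y^\sigma\subset H^\sigma(\Sigma).
\end{equation}
In particular, functions in $X^0$ are continuous in $t$ with values in $L^2(\R^{n-1})$.

\begin{lem}\label{lem:cut}
Let $0\le\sigma<\frac12$. Multiplication by the indicator function of $\{t>T\}$ or of $\{t<T\}$ is bounded on $Y^\sigma$, uniformly in $T\in\R$.
\end{lem}

\begin{proof}
The weight defining $Y^\sigma$ is comparable to $k^{2\sigma}(k/\delta)^{1/2}$. If $\delta\ge|\xi|$, then $k\simeq\delta$, and otherwise $k\simeq|\xi|$. In both cases
\[
\frac{k^{1+2\sigma}}{|\lambda|}\simeq\langle\tau\rangle^{2\sigma}+|\xi|^{2\sigma}+|\xi|^{2\sigma+\frac12}\sum_\pm\langle\tau\pm|\xi|\rangle^{-\frac12}.
\]
For fixed $\xi$, each term on the right defines a multiple of the squared norm of $H^r(\R)$ with $r\in\{\sigma,0,-\frac14\}$, possibly after multiplication by $e^{\pm it|\xi|}$. The indicator function of a half-line commutes with this multiplication, and it is a bounded multiplier on $H^r(\R)$ for $|r|<\frac12$, see \cite[Chapter 1, Section 11]{LM72}.
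\end{proof}

We write $\cE Z=e^{-x_n\Lambda}Z$ for the extension of $Z$ to $\R\times\R^n_+$. Further, $\Pi_0$ denotes the Fourier projection onto $\{\kappa<1\}$ and $\Pi_j$, $j\ge1$, the one onto $\{2^{j-1}\le\kappa<2^j\}$.

\begin{prop}\label{prop:ext}
Let $Z\in X^0$ and $V=\cE Z$.
\begin{itemize}
\item[(i)] If $Z\in X^\sigma$ with $0\le\sigma\le1$, then $t\mapsto(V(t),\p_tV(t))$ is continuous with values in $H^{1+\sigma}(\R^n_+)\times H^\sigma(\R^n_+)$, and its norm is at most $C\|Z\|_{X^\sigma}$.
\item[(ii)] For all $t$ we have $\|V(t)\|_{B^{3/2}_{2,\infty}}+\|\p_tV(t)\|_{B^{1/2}_{2,\infty}}\le C\sup_{j\ge0}2^{j/2}\|\Pi_jZ\|_{X^0}$.
\item[(iii)] If $\Lambda Z$ vanishes for $t<0$, then so do $Z$ and $z=e^tV$, and
\[
\cB(z,\zeta)=\int_{\Sigma_+}e^t(\Lambda Z)\,\zeta
\]
for all $\zeta\in H^1(Q)$ which vanish for large $t$.
\end{itemize}
\end{prop}

\begin{proof}
By density it suffices to prove (i) when $\hat Z$ has compact support. Then all derivatives of $V$ are in $L^2(\R\times\R^n_+)$. Let $E(t)=\int_{\R^n_+}|(\p_t+1)V|^2+|\nabla V|^2\,dx$. Multiplying $LV=0$ by $(\p_t+1)V$ gives
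\[
\tfrac12E'+E=\int_{\R^{n-1}}\Lambda Z\,(\p_t+1)Z\,dx' .
\]
We integrate over $(-\infty,T)$. By Lemma \ref{lem:cut} and since $\langle\tau\rangle^2|\lambda|/k\le k|\lambda|$,
\[
E(T)\le2\big(\one_{\{t<T\}}\Lambda Z,(\p_t+1)Z\big)\le2\|\one_{\{t<T\}}\Lambda Z\|_{Y^0}\|Z\|_{X^0}\le C\|Z\|_{X^0}^2 .
\]
The $L^2$ norm of $V(T)=\int_{-\infty}^Te^{t-T}(\p_t+1)V\,dt$ is at most $\sup E^{1/2}$. This proves (i) for $\sigma=0$. The case $\sigma=1$ follows because $\nabla V=\cE(\nabla'Z,-\Lambda Z)$ and $|\xi|,|\lambda|\le k$. Interpolation gives the remaining cases.

Let $M$ be the supremum in (ii). For $J\ge0$ we have
\[
\Big\|\sum_{j\le J}\Pi_jZ\Big\|_{X^1}\le CM2^{J/2},\qquad\Big\|\sum_{j>J}\Pi_jZ\Big\|_{X^0}\le CM2^{-J/2}.
\]
By (i) this bounds the norm of $(V(t),\p_tV(t))$ in $(H^1\times L^2,H^2\times H^1)_{1/2,\infty}$ by $CM$, which is (ii).

The first claim in (iii) is contained in Lemma \ref{lem:symbol}(iii). The second one is Green's formula. Indeed, extend $\zeta$ to an $H^1$ function on $\R\times\R^n_+$ with compact support in time. The formula on $\R\times\R^n_+$ holds if $\hat Z$ has compact support, it passes to the limit in $X^0$, and negative times do not contribute to the limit.
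\end{proof}

We now introduce the multipliers. For $h>0$ let
\[
\Psi_h(\tau,\xi)=\big(1-e^{ih\tau}+ih\tau\big)+\big(1-e^{-h^2|\xi|^2}\big).
\]
If $\Gamma_h$ is the Gaussian probability density on $\R^{n-1}$ corresponding to the symbol $e^{-h^2|\xi|^2}$, then
\begin{equation}\label{eq:Psi}
\Psi_h(D)G=\big(G-G(\cdot+h,\cdot)+h\,\p_tG\big)+\big(G-\Gamma_h*_{x'}G\big).
\end{equation}
We also set
\[
\Phi_0=1+|\xi|+i\tau,\qquad\Phi_\sigma=1+\int_0^\infty\Psi_h\,\frac{dh}{h^{2+2\sigma}}\quad\text{for }0<\sigma<\tfrac12 .
\]
For $0<\sigma<\frac12$, the operator $1-\Phi_\sigma(D)$ generates a stable process of index $1+2\sigma$ whose $t$-component only jumps forward. The threshold $s=\frac32$ corresponds to the index $2$.

\begin{lem}\label{lem:mult}
\begin{itemize}
\item[(i)] We have $|\Psi_h|\le C\min(h^2\kappa^2,h\kappa)$ and $\Ree(\lambda\overline{\Psi_h})\ge0$. If $1\le h\kappa\le2$, then $\Ree(\lambda\overline{\Psi_h})\ge c|\lambda|$.
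\item[(ii)] For $0\le\sigma<\frac12$ we have $|\Phi_\sigma|\le Ck^{1+2\sigma}$ and $\Ree(\lambda\overline{\Phi_\sigma})\ge ck^{1+2\sigma}|\lambda|$.
\end{itemize}
\end{lem}

\begin{proof}
The upper bound in (i) follows from Taylor's formula. Next,
\[
\Ree(\lambda\overline{\Psi_h})=(1-\cos h\tau)\Ree\lambda+(h\tau-\sin h\tau)\Imm\lambda+(1-e^{-h^2|\xi|^2})\Ree\lambda .
\]
All three terms are nonnegative, since $\Imm\lambda$ has the sign of $\tau$. Let $1\le h\kappa\le2$. If $h|\tau|\ge\frac12$, the sum of the first two terms is at least $c(\Ree\lambda+|\Imm\lambda|)$. Otherwise $h|\xi|\ge\frac12\ge h|\tau|$, and the third term is at least $c|\lambda|$ by \eqref{eq:elliptic}.

For $\sigma=0$, assertion (ii) follows from \eqref{eq:symbol}. For $0<\sigma<\frac12$, part (i) shows that the integral defining $\Phi_\sigma$ converges absolutely and is bounded by $C\kappa^{1+2\sigma}$. Keeping only $h\in[1/\kappa,2/\kappa]$ we obtain $\Ree(\lambda\overline{\Phi_\sigma})\ge\Ree\lambda+c\kappa^{1+2\sigma}|\lambda|$. This suffices, because $|\lambda|\le\sqrt2\le\sqrt2\,\Ree\lambda$ for $\kappa\le1$.
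\end{proof}

\section{Reduction to the Boundary}\label{sec:red}

In this section we split off a free wave and are left with the following problem on $\Sigma$. Given $a$ and $b$, find $Z\in X^0$ such that $G:=Z+a$ and $P:=\Lambda Z-\one_+b$ satisfy
\begin{equation}\label{eq:bdry}
P=0\ \text{ for }t<0,\qquad P\ge0,\quad G\ge0,\quad PG=0\ \text{ a.e. on }\Sigma_+ .
\end{equation}

\begin{prop}\label{prop:red}
Let the data be of class $s\in[1,2]$, and let $\sigma=s-1$. There are functions
\[
w\in C([0,\infty);H^s(\R^n_+))\cap C^1([0,\infty);H^{s-1}(\R^n_+)),\qquad a\in X^\sigma,\qquad b\in Y^\sigma
\]
with $a(0,\cdot)\ge0$ and
\[
\sup_{t\ge0}e^{-t}\big(\|w(t)\|_{H^s}+\|\p_tw(t)\|_{H^{s-1}}\big)+\|a\|_{X^\sigma}+\|b\|_{Y^\sigma}\le C\cN_s
\]
which have the following property: if $Z\in X^0$ solves \eqref{eq:bdry}, then $u=w+e^t\cE Z$ is a weak solution of \eqref{eq:main} with contact force $p=e^tP$. If $s>\frac32$, then in addition
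\begin{equation}\label{eq:sup}
\sup_{t\in\R}\Big(\|\nabla_{t,x'}a(t)\|_{L^2(\R^{n-1})}+\|b(t)\|_{L^2(\R^{n-1})}\Big)\le C\cN_s .
\end{equation}
\end{prop}

\begin{proof}
We extend $u_0,u_1$ to $\R^n$ and $f$ to $\R^{1+n}$ by bounded extension operators, and let $w$ solve the linear wave equation in $\R^{1+n}$ with these data. The norm of $(w(t),\p_tw(t))$ in $H^s\times H^{s-1}$ is at most $C\langle t\rangle^2\cN_s$. Fix a smooth function $\chi(t)$ which equals $1$ for $t\ge0$ and $0$ for $t\le-1$, and put $W=\chi e^{-t}w$. Then
\[
LW=F:=e^{-t}(\chi f+2\chi'\p_tw+\chi''w),\qquad\|F\|_{H^\sigma(\R^{1+n})}\le C\cN_s .
\]
For the term containing $\p_tw$ we have used that $\p_tw\in L^2_tH^\sigma_x$ and $\p_t^2w\in L^2_tH^{\sigma-1}_x$ locally in time, together with the inequality $\langle\tau\rangle^\sigma\le C(R^\sigma+|\tau|R^{\sigma-1})$ for $R\ge1$.

For almost every $(\tau,\xi)$ the equation $(\lambda^2-\p_n^2)\hat W=\hat F$ on $\R$ gives
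\[
\hat W|_{x_n=0}=\frac1{2\lambda}\int_\R e^{-\lambda|y|}\hat F(y)\,dy,\qquad
\p_n\hat W|_{x_n=0}=\frac12\int_\R\operatorname{sgn}(y)\,e^{-\lambda|y|}\hat F(y)\,dy .
\]
By the Cauchy--Schwarz inequality and \eqref{eq:symbol},
\[
k|\lambda|\,\big|\hat W|_{x_n=0}\big|^2+\frac k{|\lambda|}\big|\p_n\hat W|_{x_n=0}\big|^2
\le\frac{k}{2|\lambda|\Ree\lambda}\int_\R|\hat F|^2\,dy\le C\int_\R|\hat F|^2\,dy .
\]
We multiply by $k^{2\sigma}$ and integrate. In view of \eqref{eq:embed}, the functions
\[
a=W|_\Sigma-\chi e^{-t}\varphi,\qquad b=\p_nW|_\Sigma
\]
satisfy the asserted bounds. Also $a(0,\cdot)=u_0(\cdot,0)-\varphi(0,\cdot)\ge0$. If $s>\frac32$, then \eqref{eq:sup} follows from the trace theorem, applied to $\nabla_{t,x}w(t)\in H^{s-1}(\R^n)$ and to $\nabla_{t,x'}\varphi\in H^{s-1}(\Sigma)$.

For $\zeta\in H^1(Q)$ vanishing for large $t$ we have
\[
\cB(w,\zeta)-\int_Qf\zeta-\int_{\R^n_+}u_1\,\zeta(0)=-\int_{\Sigma_+}e^tb\,\zeta .
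\]
This is Green's formula for smooth data, and it extends to general data by the estimate for $b$. Now let $Z$ solve \eqref{eq:bdry}. Then $\Lambda Z=P+\one_+b$ vanishes for $t<0$. By Proposition \ref{prop:ext}, $u=w+e^t\cE Z$ has the initial data $(u_0,u_1)$ and satisfies the last identity with right hand side $\int_{\Sigma_+}e^tP\zeta$. On $\Sigma_+$ we have $u-\varphi=e^tG$. Thus $u$ is admissible, and $\int_{\Sigma_+}e^tP(v-u)=\int_{\Sigma_+}e^tP(v-\varphi)\ge0$ for all $v$ as in \eqref{eq:weak}.
\end{proof}

The next proposition contains the main nonlinear estimate.

\begin{prop}\label{prop:bdry}
Let $0\le\sigma<\frac12$, let $a\in X^\sigma$ with $a(0,\cdot)\ge0$, and let $b\in Y^\sigma$. Then \eqref{eq:bdry} has a solution with
\[
\|Z\|_{X^\sigma}+\|P\|_{Y^\sigma}\le C\big(\|a\|_{X^\sigma}+\|b\|_{Y^\sigma}\big).
\]
\end{prop}

\begin{proof}
By Lemmas \ref{lem:cut} and \ref{lem:symbol}(iii), the function $\Lambda^{-1}(\one_+b)$ belongs to $X^\sigma$ and vanishes for $t\le0$. Adding it to $a$ and subtracting it from $Z$ changes neither $G$ nor $P$ nor $a(0,\cdot)$. We may therefore assume that $b=0$.

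\emph{(i) Penalization.} Suppose for the moment that also $a\in H^1(\Sigma)$. For $M>0$ we consider
\begin{equation}\label{eq:pen}
\Lambda Z=P:=M\one_+(Z+a)^- .
\end{equation}
This is the fixed point equation $Z=M(\Lambda+M)^{-1}[Z+\one_+(Z+a)^-]$. The expression in square brackets is pointwise $1$-Lipschitz in $Z$, and $|\lambda+M|\ge1+M$. So there is a unique solution $Z\in L^2(\Sigma)$. It vanishes for $t<0$ by Lemma \ref{lem:symbol}(iii).

Let $a^*=a$ for $t>0$ and $a^*=|a|$ for $t<0$. Since $a(0,\cdot)\ge0$, we have $a^*\in H^1(\Sigma)$, and $P=M(Z+a^*)^-$ on all of $\Sigma$. The operator $\Lambda^{-1}$ gains half a derivative, and taking negative parts preserves $H^{1/2}$ and $H^1$. Hence we obtain successively $Z\in H^{1/2}$, $P\in H^{1/2}$, $Z\in H^1$ and $P\in H^1$. In particular $G=Z+a\in H^1(\Sigma)$, $G(0,\cdot)\ge0$, and $\|Z\|_{X^\sigma}=\|P\|_{Y^\sigma}<\infty$.

\emph{(ii) A bound independent of $M$.} Let $J(r)=\frac M2(r^-)^2$, so that $P=-J'(G)$ on $\Sigma_+$. Then
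\[
(P,G)\le0,\qquad(P,\p_tG)=\int_{\R^{n-1}}J(G(0,x'))\,dx'=0 .
\]
For every shift $y=(h,y')$ with $h\ge0$, the convexity of $J$ gives
\[
\big(P,G-G(\cdot+y)\big)\le\int_{\Sigma_+}J(G(\cdot+y))-J(G)=-\int_{\{0<t<h\}}J(G)\le0 .
\]
Thus $(P,G-\Gamma_h*_{x'}G)\le0$, and by \eqref{eq:Psi} also $(P,\Psi_h(D)G)\le0$, for all $h>0$. We integrate these inequalities in $h$, using $|\xi|=\pi^{-1/2}\int_0^\infty(1-e^{-h^2|\xi|^2})h^{-2}\,dh$ in the case $\sigma=0$. Fubini's theorem applies because $P,G\in H^1(\Sigma)$ and $1+2\sigma<2$. The result is
\[
\Ree\int\lambda\hat Z\;\overline{\Phi_\sigma(\hat Z+\hat a)}\,d\tau\,d\xi\le0 .
\]
Lemma \ref{lem:mult}(ii) now yields
\[
c\|Z\|_{X^\sigma}^2\le C\int k^{1+2\sigma}|\lambda|\,|\hat Z|\,|\hat a|\,d\tau\,d\xi\le C\|Z\|_{X^\sigma}\|a\|_{X^\sigma}.
\]
Therefore $\|Z\|_{X^\sigma}\le C\|a\|_{X^\sigma}$, with $C$ independent of $M$.

\emph{(iii) Passage to the limit.} Let $a$ be as in the statement. Let $a_j$ be the convolution of $a$ in $x'$ with the Fej\'er kernel at scale $1/j$. This kernel is a probability density whose Fourier transform has compact support. Hence $a_j(0,\cdot)\ge0$, $\|a_j\|_{X^\sigma}\le\|a\|_{X^\sigma}$ and $a_j\to a$ in $X^\sigma$. Since $|\lambda|\simeq k$ on every set on which $|\xi|$ is bounded, we have $a_j\in H^1(\Sigma)$.

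Let $Z_j,P_j,G_j$ correspond to \eqref{eq:pen} with $a_j$ and $M=j$. Along a subsequence, $Z_j\rightharpoonup Z$ in $X^\sigma$, and $Z$ obeys the bound from (ii). By \eqref{eq:embed}, $P_j\rightharpoonup P=\Lambda Z$ weakly in $L^2(\Sigma)$, while $G_j\to G=Z+a$ strongly in $L^2_{loc}(\Sigma)$. Thus $P\ge0$, and $P=0$ for $t<0$. Finally, $\one_+G_j^-=P_j/j\to0$ in $L^2$ and $P_jG_j=-P_j^2/j\to0$ in $L^1$. This proves \eqref{eq:bdry}.
\end{proof}

Our estimates are to hold for every weak solution, so we also need uniqueness in this class. The argument is the monotonicity argument of \cite{LS84}, localized in time.

\begin{prop}\label{prop:unique}
Two weak solutions of \eqref{eq:main} on $(0,T)$ with the same data coincide.
\end{prop}

\begin{proof}
Let $y=u-\tilde u$ be their difference, extended by zero to $t<0$. Variations which vanish on $\Sigma$ can be used with both signs in \eqref{eq:weak}. Since $y(0)=0$, they show that $y$ solves the homogeneous wave equation in $(-\infty,T)\times\R^n_+$.

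Fix $0<T_0<T_1<T$ and a smooth function $0\le\rho\le1$ with $\rho=1$ for $t\le T_0$ and $\rho=0$ for $t\ge T_1$. For $\gamma\ge1$ let $m=e^{-\gamma t}\rho$ and $U=my$. In this proof constants may depend on $y$ and $\rho$, but not on $\gamma$. The functions $u-m^2y$ and $\tilde u+m^2y$ are admissible. Adding the corresponding inequalities \eqref{eq:weak} gives
\[
0\ge\cB(y,m^2y)=\int|\nabla U|^2-|\p_tU|^2+(m')^2y^2 .
\]
As $m'=-\gamma m$ for $t\le T_0$, it follows that
\[
I:=\int|\nabla U|^2-|\p_tU|^2+\gamma^2U^2\le C\gamma e^{-2\gamma T_0}.
\]
On the other hand, $L_\gamma U=F:=e^{-\gamma t}(2\rho'\p_ty+\rho''y)$, where $\|F\|_{L^2}\le Ce^{-\gamma T_0}$ and $|\int FU|\le Ce^{-2\gamma T_0}$. Let $U_0=U|_\Sigma$. For almost every $(\tau,\xi)$ we test $(\lambda_\gamma^2-\p_n^2)\hat U=\hat F$ on $(0,\infty)$ with $e^{-\lambda_\gamma x_n}$ and with $\overline{\hat U}$. This gives
\begin{gather*}
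-\p_n\hat U|_{x_n=0}=\lambda_\gamma\hat U_0-\int_0^\infty e^{-\lambda_\gamma x_n}\hat F\,dx_n,\\
\int_0^\infty|\p_n\hat U|^2+\Ree(\lambda_\gamma^2)|\hat U|^2\,dx_n=\Ree\Big(-\p_n\hat U|_{x_n=0}\,\overline{\hat U_0}+\int_0^\infty\hat F\,\overline{\hat U}\,dx_n\Big).
\end{gather*}
Integrating and using $\Ree\lambda_\gamma\ge\gamma$, we find $I\ge\gamma\|U_0\|^2-\|F\|_{L^2}\|U_0\|-|\int FU|$. Hence $\|U_0\|\le Ce^{-\gamma T_0}$. The Dirichlet Green's function of $\lambda_\gamma^2-\p_n^2$ on $(0,\infty)$ is bounded by $e^{-|x_n-y_n|}$. Therefore
\[
\|U\|_{L^2}\le\|U_0\|+2\|F\|_{L^2}\le Ce^{-\gamma T_0}.
\]
Letting $\gamma\to\infty$ we conclude that $y=0$ for $t<T_0$.
\end{proof}

\section{Proofs of Theorems \ref{thm:opt}--\ref{thm:sharp}}\label{sec:proofs}

We begin with the propagation of regularity, which is now immediate.

\begin{proof}[Proof of Theorem \ref{thm:prop}]
Let $w,a,b$ be given by Proposition \ref{prop:red}, and let $Z$ be given by Proposition \ref{prop:bdry} with $\sigma=s-1$. Then $u=w+e^t\cE Z$ is a weak solution, and it is the only one by Proposition \ref{prop:unique}. The assertions about $u$ follow from Proposition \ref{prop:ext}(i). The bound for $e^{-t}p=P$ follows from $Y^\sigma\subset H^\sigma(\Sigma)$.
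\end{proof}

At the endpoint we use the multipliers $\Psi_h$ one at a time. Since the data need not be compatible, the function $\one_+b$ may jump at $t=0$. Its contribution is controlled by the following short time estimate.

\begin{lem}\label{lem:short}
Let the data be of class $s\in(\frac32,2]$, let $a,b$ be as in Proposition \ref{prop:red}, and let $Z\in X^0$ solve \eqref{eq:bdry}. Then
\[
\int_0^h\|Z(t)\|_{L^2(\R^{n-1})}\,dt\le C\cN_sh^2\qquad\text{for }0<h\le1 .
\]
\end{lem}

\begin{proof}
Let $m=\one_+e^{-t/h}$ and $\gamma=1+1/h$. Lemma \ref{lem:symbol}(iii) gives $\Lambda_\gamma(mZ)=mP+mb$. Put $a_0=a(0,\cdot)\ge0$ and $A=m(a-a_0)$. By \eqref{eq:sup} we have $\|a(t)-a_0\|_{L^2(\R^{n-1})}\le C\cN_st$. Therefore $A\in H^1(\Sigma)$, and
\[
\|A\|\le C\cN_sh^{3/2},\qquad\|\nabla_{t,x'}A\|+\|mb\|\le C\cN_sh^{1/2}.
\]
By Lemma \ref{lem:symbol}(i) it follows that $\|\Lambda_\gamma A\|\le C\cN_sh^{1/2}$. The function $U=mZ+A=m(G-a_0)$ satisfies $(mP,U)=-(m^2P,a_0)\le0$. Consequently
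\[
\gamma\|U\|^2\le(\Lambda_\gamma U,U)\le(mb+\Lambda_\gamma A,U)\le C\cN_sh^{1/2}\|U\| .
\]
Hence $\|mZ\|\le\|U\|+\|A\|\le C\cN_sh^{3/2}$. The claim follows from the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:opt}]
We may assume that $\frac32<s\le\frac74$. Put $\sigma=s-1$ and $\sigma'=1-\sigma\in[\frac14,\frac12)$. Let $w$, $a\in X^\sigma$ and $b\in Y^\sigma$ be given by Proposition \ref{prop:red}. Proposition \ref{prop:bdry}, applied with the exponent $\sigma'$, provides a solution of \eqref{eq:bdry} with
\[
\|Z\|_{X^{\sigma'}}+\|P\|_{Y^{\sigma'}}\le C\cN_s ,
\]
and $u=w+e^t\cE Z$ is the unique weak solution of \eqref{eq:main}.

\emph{(i) The Taylor remainder.} As $\sigma'\ge\frac14$, the functions $Z$ and $G$ belong to $H^1(\Sigma)$ by \eqref{eq:embed}. Thus $G=\p_tG=0$ almost everywhere on $\{P>0\}$. This set is contained in $\Sigma_+$, where $G\ge0$. By \eqref{eq:Psi} we obtain $P\,\Psi_h(D)G\le0$ almost everywhere. Let $0<h\le1$. Inserting $G=Z+a$ and $P=\Lambda Z-\one_+b$ gives
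\begin{equation}\label{eq:key}
(\Lambda Z,\Psi_h(D)Z)\le-(P,\Psi_h(D)a)+(\one_+b,\Psi_h(D)Z).
\end{equation}
Since $Z$ vanishes for $t<0$, we have $\Psi_h(D)Z=-Z(\cdot+h,\cdot)$ there. Hence
\[
(\one_+b,\Psi_h(D)Z)=(b,\Psi_h(D)Z)+\int_{-h}^0\int_{\R^{n-1}}b(t,x')\,Z(t+h,x')\,dx'\,dt .
\]
The last integral is at most $C\cN_s^2h^2$, by \eqref{eq:sup} and Lemma \ref{lem:short}. For the other two terms we use $|\Psi_h|\le Ch^2k^2$ and $\sigma+\sigma'=1$:
\[
|(P,\Psi_h(D)a)|+|(b,\Psi_h(D)Z)|\le Ch^2\big(\|P\|_{Y^{\sigma'}}\|a\|_{X^\sigma}+\|b\|_{Y^\sigma}\|Z\|_{X^{\sigma'}}\big)\le C\cN_s^2h^2 .
\]
By Lemma \ref{lem:mult}(i), inequality \eqref{eq:key} therefore implies
\[
\int_{\{1\le h\kappa\le2\}}|\lambda|\,|\hat Z|^2\,d\tau\,d\xi\le C\cN_s^2h^2 .
\]
We choose $h=2^{1-j}$ for $j\ge1$ and use $\|Z\|_{X^0}\le C\cN_s$ for $j=0$. This yields
\begin{equation}\label{eq:dyadic}
\|\Pi_jZ\|_{X^0}\le C\cN_s2^{-j/2}\qquad\text{for all }j\ge0 .
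\end{equation}

\emph{(ii) Proof of \eqref{eq:opt}.} The bounds for $u$ and $\p_tu$ follow from \eqref{eq:dyadic}, Proposition \ref{prop:ext}(ii) and the estimate for $w$. Since $\|\Pi_j\Lambda Z\|\le\|\Pi_jZ\|_{X^0}$, the function $\Lambda Z$ is bounded by $C\cN_s$ in $B^{1/2}_{2,\infty}(\Sigma)$. So is $\one_+b$. Indeed, $b\in H^\sigma(\Sigma)$ with $\sigma>\frac12$, and for every shift $y$
\[
\|(\one_+b)(\cdot+y)-\one_+b\|\le\|b(\cdot+y)-b\|+|y|^{1/2}\sup_t\|b(t)\|_{L^2(\R^{n-1})}.
\]
This gives the bound for $e^{-t}p=\Lambda Z-\one_+b$.

\emph{(iii) H\"older continuity.} For $n=2$ we have the embeddings $B^{3/2}_{2,\infty}\subset C^{0,\frac12}$ and $B^{1/2}_{2,\infty}\subset L^{4,\infty}$. By the first one, $u(t)$ is bounded in $C^{0,\frac12}(\overline{\R^2_+})$ for $t\le T$. Let $x\in\overline{\R^2_+}$, $0\le t<t+r\le T$ and $B=B_r(x)\cap\R^2_+$. By the second embedding, $\int_B|\p_tu|\,dx\le C_Tr^{3/2}$ at all times up to $T$. So the averages of $u(t)$ and $u(t+r)$ over $B$ differ by at most $C_Tr^{1/2}$. The same is then true of $u(t,x)$ and $u(t+r,x)$.
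\end{proof}

For the counterexample we prescribe the contact force and read off the obstacle. The impact front moves faster than the speed of propagation, and a part of it acts as a lens with focus at $(t,x)=(4,e_n)$, where $e_n=(0,\dots,0,1)$.

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
\emph{(i) Construction.} We identify $y\in\R^{n-1}$ with $(y,0)$, so that $|e_n-y|=\langle y\rangle$. Let $\Theta:\R\to\R$ be smooth and convex, with $\Theta(r)=2$ for $r\le\frac32$ and $\Theta(r)=r$ for $r\ge\frac52$. Put $\theta(y)=\Theta(4-\langle y\rangle)$. Then $2\le\theta\le3$ and $\sup|\nabla\theta|<1$. Moreover, $\theta=2$ for $|y|\ge3$, and
\begin{equation}\label{eq:lens}
\theta(y)\ge4-|e_n-y|,\quad\text{with equality for }|y|\le1 .
\end{equation}
Choose $\eta\in C_c^\infty(\Sigma_+)$ with $\eta\ge0$ and $\eta=1$ on $[1,5]\times\{|y|\le8\}$. We define
\[
p(t,y)=\eta(t,y)\,\one_{\{t>\theta(y)\}},\qquad u=e^t\cE\Lambda^{-1}(e^{-t}p).
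\]
As $e^{-t}p\in H^{1/4}(\Sigma)\subset Y^0$, Proposition \ref{prop:ext} shows that $u$ is a finite energy solution of the homogeneous wave equation with zero initial data and Neumann datum $p$. Its even reflection in $x_n$ has the source $2p\,\delta_{\{x_n=0\}}$ and vanishes for $t<0$. Convolution with the fundamental solution gives
\begin{equation}\label{eq:kernel}
u(t,x)=\begin{cases}
\displaystyle\frac1{2\pi}\int_{\R^2}\frac{p(t-|x-y|,y)}{|x-y|}\,dy&\text{if }n=3,\\[3mm]
\displaystyle\frac1\pi\int_\R\int_{|x-y|}^\infty\frac{p(t-r,y)}{\sqrt{r^2-|x-y|^2}}\,dr\,dy&\text{if }n=2 .
\end{cases}
\end{equation}
On $\Sigma$ the substitution $y=x'-rv$ turns this into
\[
u(t,x',0)=\int\int_0^\infty p(t-r,x'-rv)\,dr\,d\mu(v).
\]
Here $\mu$ is a probability measure on $\{|v|\le1\}$: the uniform measure on the unit circle if $n=3$, and $\pi^{-1}(1-v^2)^{-1/2}dv$ if $n=2$.

Since $\sup|\nabla\theta|<1$, the function $r\mapsto r+\theta(x'-rv)$ has a derivative bounded below by a positive constant. So it takes the value $t$ at exactly one point $S=S(t,x',v)$. This point depends smoothly on $(t,x',v)$ and has the sign of $t-\theta(x')$. Hence
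\[
\varphi_0(t,x')=\int\int_0^{S(t,x',v)}\eta(t-r,x'-rv)\,dr\,d\mu(v)
\]
is a smooth function. On $\Sigma$ we have $u=\varphi_0\ge0$ where $t>\theta(x')$, and $u=0\ge\varphi_0$ where $t\le\theta(x')$. Let $\varphi=\zeta\varphi_0$, where $\zeta\in C_c^\infty(\Sigma_+)$, $0\le\zeta\le1$ and $\zeta=1$ on $\supp\eta$. Then $u\ge\varphi$ on $\Sigma$, with equality where $p>0$. By Proposition \ref{prop:ext}(iii), $u$ is the weak solution of \eqref{eq:main} with this obstacle, and $p$ is its contact force.

\emph{(ii) The jump.} Let $5<|x'|<7$ and $t<3$. On the part of $\Sigma$ which contributes to \eqref{eq:kernel} at such a point, $p$ coincides with $\one_{\{t>2\}}$. Therefore
\[
u(t,x)=\max(t-2-x_n,0).
\]
For $2<t<3$ the functions $\p_tu(t)$ and $\p_nu(t)$ thus jump across a piece of a hyperplane, and so does $p$. For such functions, differences of small step $h$ in the normal direction have $L^2$ norm at least $ch^{1/2}$. This excludes $B^{1/2}_{2,q}$ for $q<\infty$ and proves assertion (i) of the theorem.

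\emph{(iii) The focus.} If $t+|x-e_n|<4$, then \eqref{eq:lens} gives $t-|x-y|<4-|e_n-y|\le\theta(y)$ for all $y$. Hence $u=0$ in this open backward cone.

Now let $|x-e_n|<\frac12$, $t<5$ and $\varepsilon:=t-4-|x-e_n|>0$. For $|y|\le1$ we have $|x-y|<2$ and, by \eqref{eq:lens}, $t-|x-y|\ge\theta(y)+\varepsilon$. So $p(t-r,y)=1$ for $|x-y|\le r<|x-y|+\varepsilon$. Since $p\ge0$, formula \eqref{eq:kernel} yields
\[
u(t,x)\ge\tfrac14\quad\text{if }n=3,\qquad u(t,x)\ge c\sqrt\varepsilon\quad\text{if }n=2 .
\]
Both open cones have their vertex at $(4,e_n)\in Q$. This proves assertion (ii).
\end{proof}

\begin{rmk}\label{rmk:highdim}
In any dimension, let $0\le\eta\in C_c^\infty(\R^{n-1})$ with $\eta\not\equiv0$. The function $u=\eta(x')\max(t-1-x_n,0)$ solves \eqref{eq:main} with
\[
u_0=u_1=0,\qquad\varphi=(t-1)\eta,\qquad f=-\max(t-1-x_n,0)\,\Delta'\eta .
\]
If $f$ and $\varphi$ are cut off smoothly outside $\{|t|\le2\}$, the data are of class $2$. By Proposition \ref{prop:unique} the solution does not change for $t<2$. For $1<t<2$ both $\p_tu(t)$ and $\p_nu(t)$ have a jump, and $p$ jumps at $t=1$. Hence none of the spaces $B^{r}_{2,\infty}$ in \eqref{eq:opt} can be replaced by $B^r_{2,q}$ with $q<\infty$, and the range of $s$ in Theorem \ref{thm:prop} is optimal for all $n\ge2$.
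\end{rmk}

\begin{thebibliography}{99}

\bibitem{AC04}
I.~Athanasopoulos and L.~A. Caffarelli.
\newblock Optimal regularity of lower dimensional obstacle problems.
\newblock {\em Zap. Nauchn. Sem. POMI}, 310:49--66, 2004.

\bibitem{BL76}
J.~Bergh and J.~L\"ofstr\"om.
\newblock {\em Interpolation spaces. An introduction}.
\newblock Springer, 1976.

\bibitem{C99}
J.~Cooper.
\newblock Two variational inequality problems for the wave equation in a half-space.
\newblock {\em J. Math. Anal. Appl.}, 232:434--460, 1999.

\bibitem{CC03}
A.~C\'ordoba and D.~C\'ordoba.
\newblock A pointwise estimate for fractionary derivatives with applications to partial differential equations.
\newblock {\em Proc. Natl. Acad. Sci. USA}, 100:15316--15317, 2003.

\bibitem{Co65}
P.~Courr\`ege.
\newblock Sur la forme int\'egro-diff\'erentielle des op\'erateurs de $C_k^\infty$ dans $C$ satisfaisant au principe du maximum.
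\newblock {\em S\'eminaire Brelot--Choquet--Deny}, 10, expos\'e 2, 1965/66.

\bibitem{DGPT17}
D.~Danielli, N.~Garofalo, A.~Petrosyan, and T.~To.
\newblock Optimal regularity and the free boundary in the parabolic {S}ignorini problem.
\newblock {\em Mem. Amer. Math. Soc.}, 249(1181), 2017.

\bibitem{DL76}
G.~Duvaut and J.-L. Lions.
\newblock {\em Inequalities in mechanics and physics}.
\newblock Springer, 1976.

\bibitem{EJK05}
C.~Eck, J.~Jaru\v{s}ek, and M.~Krbec.
\newblock {\em Unilateral contact problems. Variational methods and existence theorems}.
\newblock Chapman \& Hall/CRC, 2005.

\bibitem{FF20}
X.~Fern\'andez-Real and A.~Figalli.
\newblock On the obstacle problem for the 1{D} wave equation.
\newblock {\em Math. Eng.}, 2:584--597, 2020.

\bibitem{GMOS18}
H.~Gimperlein, F.~Meyer, C.~\"Ozdemir, and E.~P. Stephan.
\newblock Time domain boundary elements for dynamic contact problems.
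\newblock {\em Comput. Methods Appl. Mech. Engrg.}, 333:147--175, 2018.

\bibitem{K89}
J.~U. Kim.
\newblock A boundary thin obstacle problem for a wave equation.
\newblock {\em Comm. Partial Differential Equations}, 14:1011--1026, 1989.

\bibitem{LS84}
G.~Lebeau and M.~Schatzman.
\newblock A wave problem in a half-space with a unilateral constraint at the boundary.
\newblock {\em J. Differential Equations}, 53:309--361, 1984.

\bibitem{LM72}
J.-L. Lions and E.~Magenes.
\newblock {\em Non-homogeneous boundary value problems and applications, Vol.~I}.
\newblock Springer, 1972.

\bibitem{S80}
M.~Schatzman.
\newblock A hyperbolic problem of second order with unilateral constraints: the vibrating string with a concave obstacle.
\newblock {\em J. Math. Anal. Appl.}, 73:138--191, 1980.

\bibitem{T78}
H.~Triebel.
\newblock {\em Interpolation theory, function spaces, differential operators}.
\newblock North-Holland, 1978.

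\end{thebibliography}

\end{document}
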